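# First ℓᵖ-cohomology of random groups at every density, and property (T) at density 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a random group in Gromov's density model, with relators of length $\ell$. We prove that at every density $0<d<1/2$, with high probability, $H^1(G,\ell^pG)=0$ for all $1<p\le c\ell$. This range is optimal up to the constant. It determines all $L^2$-Betti numbers of $G$ and shows that $G$ virtually algebraically fibres when $d<1/6$. We also prove that $G$ has property (T) at the critical density $d=1/4$, and that for $d>1/4$ it has the fixed point property on $L^p$ for $p$ up to order $\ell$.

## 1. Introduction

Fix $n\ge2$ and put $q=2n-1$. Let
$$G=\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle,$$
where the $r_i$ are independent, uniformly random, cyclically reduced words of length $\ell$. *Density $d$* means $m=\lfloor q^{d\ell}\rfloor$. We write *w.h.p.* for "with probability tending to $1$ as $\ell\to\infty$". For $d<1/2$, w.h.p. $G$ is infinite and hyperbolic, and its presentation complex is aspherical [Gr, O1, O2].

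A group has property $F_X$ if every affine isometric action on the real Banach space $X$ has a fixed point. It has $FL^p$ if this holds for all $L^p$-spaces. For finitely generated groups, $FL^2$ is equivalent to property (T).

### Previous results

*$L^2$-Betti numbers.* For fixed $m$, Kielak, Kropholler and Wilkes [KKW] conjectured that $b_1^{(2)}(G)=\max(n-m-1,0)$ w.h.p. Donoso-Echenique and Silva [DS] recently proved this, and they note that their method does not extend to any positive density. Vanishing of $b_1^{(2)}$ does not pass to quotients, so the density case is a separate problem. At positive density, $b_1^{(2)}(G)=0$ was known for $n=2$ and $d<1/6$ [KKW], and wherever property (T) was known.

*Property (T).* Żuk [Z] and Kotowski–Kotowski [KK] proved (T) for $d>1/3$. Oppenheim [Op2] recently proved it for $d>1/4$. Ashcroft [As] showed that it fails for $d<1/4$. These statements do not cover $d=1/4$.

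*Banach spaces.* Following work of Druţu and Mackay [DM], Oppenheim [Op1] treated $d>1/3$ with $3\mid\ell$. He proved $FL^p$ for $p\le c\ell$, and $F_X$ for uniformly curved $X$. For $d>1/4$ he proved $FL^p$ for $p\le c\sqrt{\ell/\log\ell}$ [Op2].

### New results

**Theorem A.** For every $n\ge2$ and $0<d<1/2$ there is $c>0$ such that, w.h.p. at density $d$,
$$H^1(G,\ell^pG)=0\qquad\text{for all }1<p\le c\ell .$$

**Corollary.** Let $n\ge2$ and $0<d<1/2$. The following hold w.h.p.

1. $b_2^{(2)}(G)=m-n+1$, and all other $L^2$-Betti numbers vanish.
2. The critical exponent $\inf\{p>1:H^1(G,\ell^pG)\ne0\}$ lies between $c\ell$ and $C\ell$, for positive constants depending only on $n$ and $d$.
3. If $d<1/6$, a finite-index subgroup of $G$ maps onto $\mathbb Z$ with finitely generated kernel. Moreover, $G$ has absolute rank gradient $0$ and cost $1$.

The critical exponent is at most the conformal dimension of $\partial G$. Thus (2) strengthens, up to constants, the linear lower bounds for conformal dimension due to Mackay [M1, M2] and Frost [F].

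**Theorem B.** For every $n\ge2$ there is $\kappa_0$ with the following property. Suppose that $m=m(\ell)\le q^{\ell/3}$ and
$$\kappa:=m\,\ell\,q^{-\ell/4}\ge\kappa_0 .$$
Then w.h.p. $G$ has $FL^p$ for all $2\le p\le\frac1{200}\log\kappa$. Moreover:

1. $G$ has property (T) w.h.p. whenever $m\ge\kappa_0q^{\ell/4}/\ell$. In particular, it has (T) at density exactly $1/4$.
2. At density $1/4<d<1/2$, w.h.p. $G$ has $FL^p$ for all $2\le p\le c\ell$, where $c=c(n,d)>0$. For each fixed uniformly curved Banach space $X$, it has $F_X$ w.h.p.

Together with [As], this shows that random groups have (T) w.h.p. if and only if $d\ge1/4$. By part (2) of the Corollary, the range $p\le c\ell$ has the optimal order. No divisibility assumption on $\ell$ is needed.

### Method

Kapovich, Rivin, Schupp and Shpilrain [KRSS] compute densities in a free group in three steps. They push the uniform measure on a sphere through the abelianization map. They average two consecutive spheres to remove a parity obstruction. They then identify the limit through its invariance.

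The abelianization map is an orbit map for an action by translations. Our argument resembles this scheme and concerns the orbit map of an arbitrary affine isometric action. We average this map over the halves of relators that begin with a given word. Each antipodal point of a relator can be reached in two ways, and this makes the averages nearly invariant up to parity. A two-sphere average then gives a nearly fixed point (Section 3).

It remains to compare relators with spheres. For Theorem A we show that long subwords of relators generate free subgroups. For Theorem B we use a martingale estimate that exploits all cyclic shifts of the relators. This gains the factor $\ell$ needed at $d=1/4$.

We also use three established ideas: diagram counting [Gr, O1], interpolation and iteration to produce fixed points [LS, Op1], and Grothendieck's inequality as a substitute for operator norm bounds on sparse random matrices [GV].

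## 2. Notation

Throughout, $\ell$ is sufficiently large. Let $S=\{x_1^{\pm1},\dots,x_n^{\pm1}\}$. For $k\ge1$, let $W_k$ be the set of reduced words of length $k$, so that $|W_k|=2nq^{k-1}\le\frac43q^k$. Put $\sigma(w)=1/|W_k|$ for $w\in W_k$.

Let $P(s,t)=q^{-1}\mathbf 1[t\ne s^{-1}]$ be the non-backtracking transition matrix on $S$. It is symmetric. On functions of sum zero it acts by $Pf(s)=-f(s^{-1})/q$. Hence $|P^j(s,t)-\frac1{2n}|\le q^{-j}$, and the number of cyclically reduced words of length $\ell$ is
$$q^\ell\operatorname{tr}P^\ell=q^\ell+n+(n-1)(-1)^\ell\ \ge\ q^\ell. \tag{1}$$
Suppose that $w\in W_k$ has first letter $s$ and last letter $t$, with $k\le\ell$. Exactly $q^{\ell-k+1}P^{\ell-k+1}(t,s)$ of these words begin with $w$. Therefore
$$\big|\,\mathbb P(r_1\text{ begins with }w)/\sigma(w)-1\,\big|\le3q^{k-\ell}. \tag{2}$$

Given the relators, let $\rho$ be chosen uniformly from the $2m\ell$ cyclic shifts of the words $r_i^{\pm1}$, counted with multiplicity. Write $\rho_k$ for its prefix of length $k$. For $w\in W_k$, let $\nu(w)$ be the proportion of choices with $\rho_k=w$. We write $\nu_k$ and $\sigma_k$ for the probability measures $\nu$ and $\sigma$ on $W_k$.

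For each $k$, the map
$$wv\longmapsto w^{-1}v^{-1}\qquad(|w|=k) \tag{3}$$
is an involution of this family of cyclic shifts. In particular, $\nu(w^{-1})=\nu(w)$.

Let $\lambda$ be the left regular representation of $G$. For a measure $\mu$ on words, put $\lambda(\mu)=\sum_w\mu(w)\lambda(w)$. Its operator norm on $\ell^pG$ is denoted by $\|\lambda(\mu)\|_p$.

## 3. A fixed point criterion

This section is deterministic. Let $G$ act by affine isometries on a Banach space $X$, with linear part $\pi$. Fix an integer $L$ with $6\le L\le\ell/10$, and set
$$k_-=\Big\lfloor\frac{\ell+L}2\Big\rfloor,\qquad k_+=\Big\lceil\frac{\ell+L}2\Big\rceil,\qquad \delta(x)=\max_{|g|\le L}\|gx-x\| .$$
Assume that $\nu(u)>0$ for all $u\in W_L$. For $x\in X$, $u\in W_L$ and $L\le k\le\ell$, define
$$M_k(u)=\sum_{w}\frac{\nu(w)}{\nu(u)}\,wx,\qquad M_k^\sigma(u)=\sum_w\frac{\sigma(w)}{\sigma(u)}\,wx .$$
Both sums run over the words $w\in W_k$ that begin with $u$. The reduced continuations of $u$ depend only on its last letter, so
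$$u^{-1}M_k^\sigma(u)\ \text{ depends on $u$ only through its last letter.} \tag{4}$$

**Proposition 1.** Suppose that for every $x\in X$ and each $k\in\{k_-,k_+\}$ there are points $y_{k,t}\in X$, $t\in S$, such that
$$\|M_k(u)-u\,y_{k,\mathrm{last}(u)}\|\le\delta(x)/64\qquad\text{for all }u\in W_L. \tag{5}$$
Then $G$ has a fixed point in $X$.

*Proof.* Fix $x$ and put $\tau=\delta(x)/32$.

*Step 1: the two routes to an antipodal point.* Let $\rho=uv_1v_2$ with $|u|=L$, $|v_1|=k_+-L$ and $|v_2|=k_--L$. The involution (3) for length $L$ sends $\rho$ to $\rho'=u^{-1}v_2^{-1}v_1^{-1}$. In $G$ we have
$$\rho_{k_+}=uv_1=v_2^{-1}=u\,\rho'_{k_-}.$$
Averaging gives $M_{k_+}(u)=u\,M_{k_-}(u^{-1})$.

For a nonempty reduced word $a$, put $Y(a)=a\,y_{k_+,\mathrm{last}(a)}$. Then $Y(wa)=wY(a)$ whenever $wa$ is reduced. Applying (5) to $u$ and to $u^{-1}$ gives
$$\|Y(u)-y_{k_-,\,\mathrm{first}(u)^{-1}}\|\le\tau\qquad(u\in W_L). \tag{6}$$

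*Step 2: $Y$ is nearly constant on spheres.* Let $a,a'\in W_j$ with $1\le j\le L-1$. Since $|S|\ge4$, there is $w\in W_{L-j}$ such that $wa$ and $wa'$ are both reduced. These two words have the same first letter. Hence (6) gives
$$\|Y(a)-Y(a')\|=\|Y(wa)-Y(wa')\|\le2\tau. \tag{7}$$

*Step 3: spheres of equal parity.* Let $a\in W_j$ and $a'\in W_{j+2i}$, where $1\le j\le j+2i\le L-1$. By (7), $\|Y(x_1^{i+j})-Y(x_2^{i+j})\|\le2\tau$. Applying $x_1^{-i}$ gives
$$\|Y(x_1^j)-Y(x_1^{-i}x_2^{i+j})\|\le2\tau .$$
These words have lengths $j$ and $j+2i$. Two further applications of (7) give
$$\|Y(a)-Y(a')\|\le6\tau. \tag{8}$$

*Step 4: average two consecutive spheres.* Put
$$x'=\frac12\sum_{a\in W_1}\sigma(a)Y(a)+\frac12\sum_{a\in W_2}\sigma(a)Y(a).$$
Let $g$ be a reduced word of length at most $L-3$, and choose $t\in S$ with $gt$ reduced. By (7), $x'$ is within $2\tau$ of $\frac12(Y(t)+Y(t^2))$. So $gx'$ is within $2\tau$ of $\frac12(Y(gt)+Y(gt^2))$. The lengths of $gt$ and $gt^2$ have opposite parities, so by (8) this last point is within $6\tau$ of $x'$. Thus $\|gx'-x'\|\le8\tau$.

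Every word of length at most $L$ is a product of two words of length at most $L-3$. Hence
$$\delta(x')\le16\tau=\delta(x)/2 .$$

*Step 5: iterate.* We have $\|M_k(u)-x\|\le\ell\,\delta(x)$. By (5), $\|y_{k,t}-x\|\le(\ell+2)\delta(x)$, and so $\|x'-x\|\le(\ell+3)\delta(x)$. Iterating $x\mapsto x'$ therefore produces a Cauchy sequence. The continuous function $\delta$ vanishes at its limit. ∎

## 4. Long subwords of relators generate free subgroups

In Sections 4 and 5 we fix $0<d<1/2$ and take $m=\lfloor q^{d\ell}\rfloor$.

For a van Kampen diagram $D$, let $|D|$ be its number of faces and $|\partial D|$ its boundary length. We use the local-to-global principle of Gromov and Papasoglu in the following form, which follows from [O2, Theorem 60].

> **Local-to-global principle.** For all $\beta>0$ and $R\ge1$ there are $K$ and $\beta'>0$, depending only on $\beta$ and $R$, with the following property. Consider a finite presentation whose relator lengths lie in $[\ell/R,\ell]$. If every reduced diagram with at most $K$ faces satisfies $|\partial D|\ge\beta\ell|D|$, then every reduced diagram satisfies $|\partial D|\ge\beta'\ell|D|$.

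**Proposition 2.** Let $m_0=\lfloor q^{d\ell/16}\rfloor$. There is $c_0>0$ such that the following holds for each integer $k\in[d\ell/4,(1-d/4)\ell]$. With probability at least $1-e^{-c_0\ell}$, the prefixes of length $k$ of $r_1,\dots,r_{m_0}$ freely generate a free subgroup of $G$ of rank $m_0$.

*Proof.* For $i\le m_0$ write $r_i=a_ib_i$ with $|a_i|=k$. Introduce new generators $t_1,\dots,t_{m_0}$, and present $G$ by the relators
$$a_it_i^{-1},\quad t_ib_i\quad(i\le m_0),\qquad\qquad r_i\quad(i>m_0). \tag{9}$$
These are cyclically reduced, with lengths in $[d\ell/4,\ell]$. Call the words $a_i$, $b_i$ $(i\le m_0)$ and $r_i$ $(i>m_0)$ *tiles*. They come in three types, and each relator in (9) contains one tile.

Put $\theta=\max(d,1/4)<1/2$. We use two facts.

**(a)** A type whose tiles have length $\ell'$ has at most $q^{\theta\ell'}$ tiles.

**(b)** The joint law of any $j$ distinct tiles is at most $2^j$ times the law of independent uniform reduced words of the same lengths.

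Fact (a) follows from the choice of $m_0$. For (b), by (1) each value of $r_i$ has probability at most $q^{-\ell}$. This is at most $2\sigma(r_i)$, and also at most $2\sigma(a_i)\sigma(b_i)$. Now use independence of the $r_i$ and take marginals.

Let $\varepsilon=d(1-2\theta)/16$. Take $K$ and $\beta'$ from the local-to-global principle with $\beta=2\varepsilon$ and $R=4/d$.

*Patterns.* Consider a reduced diagram $D$ over (9) that is homeomorphic to a disc and has at most $K$ faces. For each face, fix a relator that it bears, together with a starting point and direction for reading that relator. The *pattern* of $D$ records:

- the unlabelled plane complex;
- the type, starting point and direction of each face;
- the partition of the faces into classes bearing the same relator.

There are no vertices of degree one, since the relators are cyclically reduced. After suppressing vertices of degree two, Euler's formula leaves at most $3K$ edges. Hence there are at most $C_K\ell^{4K}$ possible patterns.

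Fix such a pattern. Order its classes so that their sizes satisfy $N_1\ge\dots\ge N_h$, and let $\ell_i$ be the tile length of class $i$. Each side of an interior $S$-labelled edge has an *address*: the class of the face on that side, and the position of the edge in its tile. The two addresses of an edge are different. Otherwise two distinct faces would read the same relator from the same position along that edge, necessarily in the same direction, and would form a cancelling pair.

Charge each interior $S$-labelled edge to the side with the lexicographically larger address. Let $f_i$ be the largest number of edges charged to a single face of class $i$. The number of interior $S$-labelled edges is then at most $\sum_iN_if_i$.

*Probability of a pattern.* Choose distinct tiles for the first $i$ classes, and expose their letters in order of address. If these tiles fit the pattern, then at least $f_1+\dots+f_i$ of their letters are prescribed by earlier letters. For independent uniform reduced words, each prescription holds with conditional probability at most $1/q$. By (a) and (b), for every $i$ the pattern occurs with probability at most
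$$2^Kq^{-E_i},\qquad\text{where }E_i=\sum_{j\le i}(f_j-\theta\ell_j).$$
So, outside an event of probability at most $C_K2^K\ell^{4K}q^{-\varepsilon\ell}$, every pattern that occurs has $E_i\le\varepsilon\ell$ for all $i$. We now work outside this event.

*Isoperimetry.* With $N_{h+1}=0$, summation by parts gives
$$\sum_iN_i(f_i-\theta\ell_i)=\sum_i(N_i-N_{i+1})E_i\le\varepsilon\ell|D| .$$
Since $\ell_i\ge d\ell/4$, it follows that
$$|\partial D|\ge\sum_iN_i\ell_i-2\sum_iN_if_i\ge(1-2\theta)\sum_iN_i\ell_i-2\varepsilon\ell|D|\ge2\varepsilon\ell|D| .$$
Summing over disc components extends this to all reduced diagrams with at most $K$ faces. By the local-to-global principle, every reduced diagram over (9) satisfies $|\partial D|\ge\beta'\ell|D|$.

*Freeness.* Suppose that a nonempty reduced word in the $t_i^{\pm1}$ is trivial in $G$. A reduced diagram for it has a disc component $D_0$, all of whose boundary edges are labelled by letters $t_i^{\pm1}$. Each relator in (9) contains at most one such letter. Hence $|\partial D_0|\le|D_0|$, which is impossible for $\ell>1/\beta'$. Since $t_i=a_i$ in $G$, the proposition follows. ∎

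**Proposition 3.** There is $\gamma\in(0,d/5]$ such that, w.h.p.,
$$\|\nu_k-\sigma_k\|_1\le q^{-\gamma\ell}\qquad\text{for all }1\le k\le d\ell/2, \tag{10}$$
$$\|\lambda(\nu_k)\|_2\le q^{-\gamma\ell}\qquad\text{for all }d\ell/4\le k\le(1-d/4)\ell. \tag{11}$$

*Proof.* The measure $\nu_k$ is an average of $2\ell$ empirical measures. Each is formed from $m$ independent samples of the law in (2). By Cauchy–Schwarz and (2),
$$\mathbb E\|\nu_k-\sigma_k\|_1\le\sqrt{|W_k|/m}+3q^{k-\ell}.$$
For $k\le d\ell/2$ this is $O(q^{-d\ell/4})$.

For (11), recall that $\|\sum_{i=1}^N\lambda(g_i)\|_2\le2\sqrt N$ when the $g_i$ freely generate a free subgroup [AO]. Fix a sign, a cyclic shift and a set $I$ of $m_0$ indices. Consider the empirical measure of the length-$k$ prefixes of the corresponding shifts of $r_i^{\pm1}$, $i\in I$. The average of these measures over all choices is $\nu_k$.

Shifting, inverting and permuting the relators changes neither their law nor $G$. So Proposition 2 applies to each choice. Since each operator has norm at most $1$, we get
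$$\mathbb E\|\lambda(\nu_k)\|_2\le2m_0^{-1/2}+e^{-c_0\ell}.$$
Markov's inequality and a union bound over $k$ give (10) and (11) for small $\gamma$. ∎

## 5. Proof of Theorem A and the Corollary

*Proof of Theorem A.* Assume (10) and (11). We must show that every affine action on $\ell^pG$ with linear part $\lambda$ has a fixed point.

First let $p\ge2$. Put
$$L=\lfloor\gamma\ell/5\rfloor,\qquad N=|W_L|\le2q^{\gamma\ell/5},\qquad j_*=\lfloor d\ell/2\rfloor .$$
By (10), $\nu(u)\ge1/(2N)$ for all $u\in W_L$. Fix $x\in\ell^pG$, $u\in W_L$ and $k\in\{k_-,k_+\}$.

Condition $\nu_{j_*}$ and $\sigma_{j_*}$ on beginning with $u$. By (10), the resulting measures are at $\ell^1$-distance at most $2Nq^{-\gamma\ell}$. Since $\|wx-x\|\le\ell\,\delta(x)$ for $w\in W_{j_*}$,
$$\|M_{j_*}(u)-M^\sigma_{j_*}(u)\|\le2Nq^{-\gamma\ell}\,\ell\,\delta(x)\le\delta(x)/128. \tag{12}$$

Now let $j_*\le j<j+b\le k$ with $b\le L$. For $v\in W_b$ define a measure $\mu_v$ on $W_j$ as follows. Put $\mu_v(w)=\nu(wv)/\nu(u)$ if $w$ begins with $u$ and $wv$ is reduced, and $\mu_v(w)=0$ otherwise. Since $wvx-wx=\lambda(w)(vx-x)$,
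$$M_{j+b}(u)-M_j(u)=\sum_{v\in W_b}\lambda(\mu_v)(vx-x).$$

The total masses $|\mu_v|$ sum to $1$, and $\|\lambda(\mu_v)\|_\infty\le|\mu_v|$. Also $0\le\mu_v\le2N\nu_j$, so (11) gives $\|\lambda(\mu_v)\|_2\le2Nq^{-\gamma\ell}$. By the Riesz–Thorin theorem and Hölder's inequality,
$$\sum_v\|\lambda(\mu_v)\|_p\le(2Nq^{-\gamma\ell})^{2/p}\sum_v|\mu_v|^{1-2/p}\le(2N^2q^{-\gamma\ell})^{2/p}\le q^{-\gamma\ell/p}.$$

The interval $[j_*,k]$ splits into at most $6/\gamma$ intervals of length at most $L$. Hence
$$\|M_k(u)-M_{j_*}(u)\|\le\frac6\gamma\,q^{-\gamma\ell/p}\,\delta(x)\le\delta(x)/128, \tag{13}$$
provided that $p\le c\ell$ with $c=\gamma\log q/\log(768/\gamma)$.

By (4), (12) and (13), condition (5) holds with $y_{k,\mathrm{last}(u)}=u^{-1}M^\sigma_{j_*}(u)$. Proposition 1 gives a fixed point.

Now let $1<p<2$. By (11), $G$ is nonamenable, so $\|\lambda(\sigma_1)\|_2<1$ by Kesten's theorem. Interpolation with $\ell^1G$ gives $\|\lambda(\sigma_1)\|_p<1$. An affine action on $\ell^pG$ with linear part $\lambda$ extends, with the same cocycle, to $\ell^2G\supset\ell^pG$. The map $x\mapsto\frac1{2n}\sum_{s\in S}sx$ is a strict contraction on both spaces. Its unique fixed point in $\ell^2G$ therefore lies in $\ell^pG$. The $G$-fixed point given by the case $p=2$ must be this point. ∎

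*Proof of the Corollary.* (1) Theorem A with $p=2$ gives $b_1^{(2)}(G)=0$. The group is infinite and has an aspherical presentation complex, so only $b_2^{(2)}(G)$ can be nonzero. It equals the Euler characteristic $1-n+m$.

(2) The lower bound is Theorem A. By Bourdon and Pajot [BP], $H^1(G,\ell^pG)\ne0$ when $p$ exceeds the Ahlfors regular conformal dimension of $\partial G$. That dimension is at most $C\ell$ w.h.p. [M1, Proposition 1.7].

(3) For $d<1/6$, w.h.p. $G$ acts properly and cocompactly on a CAT(0) cube complex [OW]. It is therefore virtually special [Ag2], hence residually finite and virtually RFRS [Ag1]. Kielak [K] proved that an infinite, finitely generated, virtually RFRS group with $b_1^{(2)}=0$ has a finite-index subgroup $H\rtimes\mathbb Z$ with $H$ finitely generated.

The subgroups $H\rtimes j\mathbb Z$ have bounded rank and unbounded index. So the absolute rank gradient, the infimum of $(\operatorname{rank}G'-1)/[G:G']$ over finite-index subgroups $G'$, is $0$. By [AN], the cost is $1$. ∎

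## 6. Equidistribution of half-relators

At density $1/4$, the measure $\nu_k$ with $k\approx\ell/2$ is supported on a tiny part of the sphere. We therefore compare it with $\sigma_k$ in a weaker norm.

Call $\varphi:W_k\to\mathbb R$ a *product function* if
$$\varphi(w'w'')=f(w')g(w''),\qquad |f|,|g|\le1,$$
where the lengths $|w'|$ and $|w''|$ are fixed and differ by at most $1$. Define
$$\operatorname{disc}_k=\max_\varphi\Big|\sum_{w\in W_k}(\nu(w)-\sigma(w))\varphi(w)\Big|,$$
the maximum being over product functions. Both measures are invariant under inversion. So the maximum is attained with the *standard split* $|w'|=\lfloor k/2\rfloor$, $|w''|=\lceil k/2\rceil$. Note that $\operatorname{disc}_1=\|\nu_1-\sigma_1\|_1$.

**Proposition 4.** There is $C_1=C_1(n)$ such that, if $m\le q^{\ell/3}$, then w.h.p.
$$\operatorname{disc}_k\le C_1\,\frac{q^{k/4}+\ell^2}{\sqrt{m\ell}}\qquad\text{for all }1\le k\le0.6\,\ell .$$

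*Proof.* Let $k\ge2$, and let $\varphi$ be a product function with the standard split. For $v\in W_{k-1}$ put
$$\bar\varphi(v)=\frac1q\sum_{s:\ vs\text{ reduced}}\varphi(vs).$$
Then $\bar\varphi$ is a product function on $W_{k-1}$. Indeed, for $k\ge3$ the averaging affects only $g$, and for $k=2$ the result is a function of one letter bounded by $1$.

Write $w^-$ for $w$ with its last letter deleted, and set
$$e_k=\max_\varphi\Big|\sum_{w\in W_k}\nu(w)\big(\varphi(w)-\bar\varphi(w^-)\big)\Big|,$$
where $\varphi$ has the standard split. Since $\sum\sigma_k\varphi=\sum\sigma_{k-1}\bar\varphi$, we have $\operatorname{disc}_k\le e_k+\operatorname{disc}_{k-1}$.

Both marginals of $\nu_2$ equal $\nu_1$, so taking $f=1$ gives $\|\nu_1-\nu_1P\|_1\le e_2$. Also $\|(\nu_1-\sigma_1)P\|_1=\operatorname{disc}_1/q$. Hence $\operatorname{disc}_1\le2e_2$, and
$$\operatorname{disc}_k\le2e_2+\sum_{j=2}^ke_j. \tag{14}$$

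It remains to bound $e_k$. The expression being maximized is bilinear in $(f,g)$, so we may take $f$ and $g$ to be $\pm1$-valued. There are at most $\exp(4q^{(k+1)/2})$ such pairs. Fix one, and consider
$$Z=\sum_\rho\big(\varphi(\rho_k)-\bar\varphi(\rho_{k-1})\big),$$
summed over all $2m\ell$ cyclic shifts.

Divide the $\ell$ starting positions into $20$ arcs, each with at most $\lceil\ell/20\rceil$ positions. Also separate the $r_i$ from the $r_i^{-1}$. This writes $Z$ as a sum of $40$ partial sums. Each partial sum $Z'$ depends only on one cyclic subword of length $\lfloor2\ell/3\rfloor$ from each relator. By (2), the joint law of these $m$ subwords is at most
$$(1+3q^{-\ell/3})^m\le e^3$$
times the law of $m$ independent uniform reduced words.

Under the latter law, expose the letters one at a time, word after word. Given all letters exposed before the last letter of $\rho_k$, the conditional mean of $\varphi(\rho_k)$ is $\bar\varphi(\rho_{k-1})$. So the terms of $Z'$ are martingale differences. They are bounded by $2$, and there are at most $m\ell$ of them. Azuma's inequality gives, under the true law,
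$$\mathbb P(|Z'|>t)\le2e^3\exp\big(-t^2/(8m\ell)\big).$$

Take $t^2=8m\ell\,(4q^{(k+1)/2}+\ell)$. A union bound over the pairs $(f,g)$, the partial sums and the values of $k$ has total failure probability $O(\ell e^{-\ell})$. Outside this event,
$$e_k\le\frac{40t}{2m\ell}=O\Big(\frac{q^{k/4}+\sqrt\ell}{\sqrt{m\ell}}\Big)\qquad\text{for all }2\le k\le0.6\,\ell .$$
Substituting into (14) completes the proof. ∎

We next pass from scalars to vectors. For a Banach space $X$, let $\omega_X(\eta)$ be the supremum of the norms of
$$T\otimes\mathrm{id}:L^2(\beta;X)\to L^2(\alpha;X).$$
Here $\alpha$ and $\beta$ range over probability measures on finite sets, and $T$ ranges over operators of norm at most $1$ on $L^1$ and on $L^\infty$, and at most $\eta$ on $L^2$. The space $X$ is *uniformly curved* if $\omega_X(\eta)\to0$ as $\eta\to0$ [P1].

**Lemma 5.** Let $(\Delta_{ab})$ be a finite real matrix such that $\sum|\Delta_{ab}|\le2$, and such that $|\sum\Delta_{ab}f(a)g(b)|\le\eta$ whenever $|f|,|g|\le1$. Let $\xi_b\in X$ have norm at most $1$. Then
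$$\sum_a\Big\|\sum_b\Delta_{ab}\xi_b\Big\|\le4\,\omega_X(\eta).$$
If $X$ is an $L^p$-space with $2\le p<\infty$, the left side is also at most $4\eta^{2/p}$.

*Proof.* We use Grothendieck's theorem in its factorization form [P2, Section 2], whose real constant is less than $2$. It gives probability vectors $\alpha',\beta'$ such that
$$\Big|\sum\Delta_{ab}f(a)g(b)\Big|\le2\eta\,\|f\|_{L^2(\alpha')}\|g\|_{L^2(\beta')}\qquad\text{for all }f,g.$$
Choose probability vectors $\alpha,\beta$ with
$$\alpha_a\ge\tfrac12\alpha'_a+\tfrac14\sum_b|\Delta_{ab}|,\qquad\beta_b\ge\tfrac12\beta'_b+\tfrac14\sum_a|\Delta_{ab}| .$$
Indices of weight zero correspond to zero rows or columns, and we discard them.

Define $(Tg)(a)=(4\alpha_a)^{-1}\sum_b\Delta_{ab}g(b)$. As a map $L^r(\beta)\to L^r(\alpha)$, this operator has norm at most $1$ for $r=1,\infty$, and at most $\eta$ for $r=2$. The sum to be estimated equals
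$$4\,\|(T\otimes\mathrm{id})\xi\|_{L^1(\alpha;X)} .$$
Bounding the $L^1$-norm by the $L^2$-norm proves the first claim.

For the second claim, Riesz–Thorin gives $\|T\|_{p\to p}\le\eta^{2/p}$. When $X$ is an $L^p$-space, Fubini's theorem gives the same bound for $T\otimes\mathrm{id}$ on $L^p(\beta;X)$. Now bound the $L^1$-norm by the $L^p$-norm. ∎

## 7. Proof of Theorem B

Assume the conclusion of Proposition 4. Put
$$L=\Big\lfloor\tfrac18\log_q\kappa\Big\rfloor .$$
Choose $\kappa_0\ge e^{400}$ so large that $\kappa\ge\kappa_0$ implies
$$L\ge6,\qquad q^L\ge8C_1,\qquad \tfrac1{24}L\log q\ge\tfrac1{200}\log\kappa .$$
Since $\kappa\le\ell q^{\ell/12}$, we have $L\le\ell/10$ and $k_+\le0.6\,\ell$.

*Step 1: conditional discrepancy.* Fix $k\in\{k_-,k_+\}$ and $u\in W_L$, and let $2L\le j\le k$. We have
$$(m\ell)^{-1/2}=\kappa^{-1/2}q^{-\ell/8}\le q^{-4L-\ell/8}.$$
Also $k\le\ell/2+L$ and $\ell^2q^{-\ell/8}\le q^{-\ell/16}$. So both $q^{j/4-\ell/8}$ and $\ell^2q^{-\ell/8}$ are at most $q^{L-(k-j)/8}$. Proposition 4 and the bound $1/\sigma(u)\le2q^L$ now give
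$$\frac{2\operatorname{disc}_j}{\sigma(u)}\le8C_1q^{-2L-(k-j)/8}\le\eta_j,\qquad\text{where }\eta_j:=q^{-L-(k-j)/8}. \tag{15}$$

Use the standard split $w=w'w''$ on $W_j$. Both parts have length at least $L$, so whether $w$ begins with $u$ depends only on $w'$. In particular, $|\nu(u)-\sigma(u)|\le\operatorname{disc}_j<\sigma(u)$, and thus $\nu(u)>0$.

If $w=w'w''$ is reduced and begins with $u$, put
$$\Delta_{w'w''}=\frac{\nu(w)}{\nu(u)}-\frac{\sigma(w)}{\sigma(u)}=\frac{\nu(w)-\sigma(w)}{\sigma(u)}+\frac{\nu(w)}{\nu(u)}\cdot\frac{\sigma(u)-\nu(u)}{\sigma(u)} .$$
Put $\Delta_{w'w''}=0$ otherwise. The first expression shows that $\sum|\Delta_{w'w''}|\le2$. Tested against a product function, each term of the second expression contributes at most $\operatorname{disc}_j/\sigma(u)$. By (15), Lemma 5 applies to $\Delta$ with $\eta=\eta_j$.

*Step 2: one block.* Let $G$ act by affine isometries on an $L^p$-space $X$, with $p\ge2$, and fix $x\in X$. Put $R_j=M_j(u)-M^\sigma_j(u)$, so that $R_L=0$.

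Let $2L\le j\le k$ and $1\le b\le L$. Write $\hat w$ for $w$ with its last $b$ letters deleted. Then
$$wx-\hat wx=\pi(w')\,\xi_{w''},\qquad\text{where }\ \xi_{w''}=w''x-\widehat{w''}x,\quad\|\xi_{w''}\|\le\delta(x).$$
Consequently,
$$R_j-R_{j-b}=\sum_{w'}\pi(w')\sum_{w''}\Delta_{w'w''}\,\xi_{w''}.$$
Each $\pi(w')$ is an isometry, so Lemma 5 gives
$$\|R_j-R_{j-b}\|\le4\,\eta_j^{2/p}\,\delta(x). \tag{16}$$

*Step 3: summing the blocks.* Cut $[L,k]$ at the multiples of $L$. All right endpoints of the resulting intervals are at least $2L$. List them in decreasing order as $j_1=k>j_2>\cdots$. Then $k-j_i\ge(i-2)L$, so $\eta_{j_i}\le q^{-iL/8}$.

Suppose that $p\le\frac1{200}\log\kappa$. Then $q^{L/(4p)}\ge e^6$, and (16) gives
$$\|M_k(u)-M_k^\sigma(u)\|\le4\,\delta(x)\sum_{i\ge1}q^{-iL/(4p)}\le\frac{4\,\delta(x)}{e^6-1}\le\frac{\delta(x)}{64}.$$
By (4), this is condition (5), and Proposition 1 gives a fixed point. The event in Proposition 4 does not depend on $p$ or on the action. This proves the main assertion.

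*Step 4: assertions (1) and (2).* Fixed point properties pass to quotients. We may therefore discard relators and assume that $m\le q^{\ell/3}$.

Assertion (1) is the case $p=2$. At density $1/4$ we have $\kappa\ge\ell/2$, which exceeds $\kappa_0$ for large $\ell$.

At density $d>1/4$, both $\log\kappa$ and $L$ are bounded below by positive multiples of $\ell$. This gives $FL^p$ for $2\le p\le c\ell$. It also shows that the number of blocks in Step 3 is bounded independently of $\ell$.

For a general Banach space $X$, Lemma 5 bounds the left side of (16) by $4\,\omega_X(q^{-L})\,\delta(x)$. If $X$ is uniformly curved, then $\omega_X(q^{-L})\to0$. Hence (5) holds for large $\ell$, and Proposition 1 gives $F_X$. ∎

## References

[AN] M. Abért, N. Nikolov, *Rank gradient, cost of groups and the rank versus Heegaard genus problem*, J. Eur. Math. Soc. 14 (2012).

[Ag1] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008).

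[Ag2] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AO] C. Akemann, P. Ostrand, *Computing norms in group C\*-algebras*, Amer. J. Math. 98 (1976).

[As] C. Ashcroft, *Random groups do not have Property (T) at densities below 1/4*, arXiv:2206.14616.

[BP] M. Bourdon, H. Pajot, *Cohomologie $\ell_p$ et espaces de Besov*, J. Reine Angew. Math. 558 (2003).

[DM] C. Druţu, J. Mackay, *Random groups, random graphs and eigenvalues of p-Laplacians*, arXiv:1607.04130.

[DS] M. Donoso-Echenique, E. Silva, *The first $\ell^2$-Betti number, cost and rank gradient of few-relator random groups*, arXiv:2610.29502.

[F] J. Frost, *Round trees and conformal dimension in random groups: low density to high density*, arXiv:2204.05165.

[Gr] M. Gromov, *Asymptotic invariants of infinite groups*, LMS Lecture Note Series 182 (1993).

[GV] O. Guédon, R. Vershynin, *Community detection in sparse networks via Grothendieck's inequality*, Probab. Theory Related Fields 165 (2016).

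[K] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).

[KK] M. Kotowski, M. Kotowski, *Random groups and property (T): Żuk's theorem revisited*, arXiv:1106.2242.

[KKW] D. Kielak, R. Kropholler, G. Wilkes, *$\ell^2$-Betti numbers and coherence of random groups*, J. London Math. Soc. (2022), arXiv:2003.06354.

[KRSS] I. Kapovich, I. Rivin, P. Schupp, V. Shpilrain, *Densities in free groups and $\mathbb Z^k$, visible points and test elements*, Math. Res. Lett. 14 (2007).

[LS] T. de Laat, M. de la Salle, *Banach space actions and $L^2$-spectral gap*, Anal. PDE 14 (2021).

[M1] J. Mackay, *Conformal dimension and random groups*, Geom. Funct. Anal. 22 (2012).

[M2] J. Mackay, *Conformal dimension via subcomplexes for small cancellation and random groups*, arXiv:1409.0802.

[O1] Y. Ollivier, *Sharp phase transition theorems for hyperbolicity of random groups*, Geom. Funct. Anal. 14 (2004).

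[O2] Y. Ollivier, *A January 2005 invitation to random groups*, Ensaios Matemáticos 10 (2005).

[Op1] I. Oppenheim, *Banach Żuk's criterion for partite complexes with application to random groups*, arXiv:2112.02929.

[Op2] I. Oppenheim, *The property (T) threshold for random groups and Banach fixed point properties*, arXiv:2609.21255.

[OW] Y. Ollivier, D. Wise, *Cubulating random groups at density less than 1/6*, Trans. Amer. Math. Soc. 363 (2011).

[P1] G. Pisier, *Complex interpolation between Hilbert, Banach and operator spaces*, Mem. Amer. Math. Soc. 208 (2010).

[P2] G. Pisier, *Grothendieck's theorem, past and present*, Bull. Amer. Math. Soc. 49 (2012).

[Z] A. Żuk, *Property (T) and Kazhdan constants for discrete groups*, Geom. Funct. Anal. 13 (2003).
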